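\documentclass[10pt]{article}
\usepackage{amsfonts,amsmath,amssymb,latexsym}

\title{Plumbing Poincar\'e-Einstein four-manifolds \\ with positive conformal infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\del}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Scal}{\mathrm{Scal}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\calG}{{\mathcal G}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\jz}{\langle z\rangle}
\newcommand{\PE}{Poincar\'e-Einstein\ }
\newenvironment{pf}{\noindent{\bf Proof:}}{\hfill$\Box$\medskip}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
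\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\begin{document}
\maketitle

\begin{abstract}
We prove that every linear plumbing of disc bundles over two-spheres carries a \PE metric whose
conformal infinity is scalar positive. It follows that every connected sum of lens spaces, prism
manifolds and copies of $S^2\times S^1$ has a smooth filling of this kind. We also determine the
homeomorphism types of such fillings of $S^3$.
\end{abstract}

\section{Introduction}

Let $M$ be a compact four-manifold with boundary $Y$ and boundary defining function $x$. A metric $g$
on its interior is Poincar\'e-Einstein (PE) if $\Ric^g=-3g$ and $x^2g$ extends to a metric on $M$.
The conformal class induced on $Y$ is the conformal infinity of $g$. It is called positive if it
contains a metric of positive scalar curvature, and we then say that $(M,g)$ is a {\it positive
filling} of $Y$. Fillings are always smooth manifolds in this paper.

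Positivity has a special place in this subject. It forces $Y$ to be connected and
$\pi_1(Y)\to\pi_1(M)$ to be onto \cite{WY}, \cite{CG}, and it is the setting of Anderson's degree
theory \cite{A1}. It is therefore natural to ask which manifolds $Y$ and $M$ occur. By Perelman's
work, a closed orientable three-manifold of positive scalar curvature is a connected sum of copies
of $S^2\times S^1$ and of spherical space forms. The latter are the lens spaces, the prism manifolds,
and those of tetrahedral, octahedral or icosahedral type. Mazzeo and Pacard \cite{MP} showed that
the boundary connected sum of two positive fillings is again one, which reduces the question for $Y$
to the space forms.

These are easy to fill by orbifolds, namely $\HH^4/\Gamma$, and it is now known that every positive
conformal class on a lens space bounds a PE orbifold \cite{MWYZ}, cf.\ also \cite{Lo}. Smooth
fillings have been much harder to find. The Page--Pope metrics \cite{PP} fill $L(p,1)$. The self-dual
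metrics of Calderbank and Singer \cite{CS} live on those resolutions of cyclic singularities whose
curves all have self-intersection at most $-3$, and come with no guarantee of positivity. Biquard
\cite{Bi3} showed that the desingularization of $\HH^4/\ZZ_2$ is obstructed, and resolved $A_1$ and
$A_2$ singularities of orbifolds satisfying special curvature conditions. Topologically, what is
needed is plumbing. Mazzeo and Pacard asked whether plumbing and surgery can be done in the PE
category, and remarked that no model for the neck was available \cite[\S 7]{MP}. In dimension four
there is a second difficulty: the boundary undergoes surgery in codimension two, so that the method
of Gromov and Lawson \cite{GrL} does not give positivity.

Our main result is that both difficulties can be overcome for linear plumbings.

\begin{theorem}
Let $n_1,\ldots,n_m$ be arbitrary integers, and let $M$ be the linear plumbing of the disc bundles
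over $S^2$ with these Euler numbers. Then $M$ carries a PE metric with positive conformal infinity,
invariant under a two-torus.
\label{th:1}
\end{theorem}

This includes the minimal resolution of every cyclic quotient singularity, and in particular of all
the $A_k$ singularities. An equivariant version of the proof handles the prism manifolds, and we
obtain the

\begin{corollary}
Every connected sum of lens spaces, prism manifolds and copies of $S^2\times S^1$ has a positive
filling.
\label{co:1}
\end{corollary}

This falls short of the full classification: we do not know how to treat summands of tetrahedral,
octahedral or icosahedral type. For the question about $M$ when $Y=S^3$, the answer is complete up
to homeomorphism.

\begin{corollary}
Let $X$ be a closed smooth four-manifold. If the complement of a ball in $X$ is a positive filling,
then $X$ is homeomorphic to $S^4$, to $\#p\,\CP^2\,\#q\,\overline{\CP}{}^2$ or to
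$\#p\,(S^2\times S^2)$. Conversely, the complement of a ball in each of these is a positive filling.
\label{co:2}
\end{corollary}

The new part of this statement is the existence in the spin case; the other examples can also be
obtained from \cite{PP} and \cite{MP}.

The construction starts from the AdS soliton \cite{HM}, the metric used in Einstein Dehn filling
\cite{A2}. It fills a flat cylinder $\TT\times\RR$, $\TT$ a two-torus, by contracting any chosen
circle in $\TT$. Our model for the neck is a {\it domain wall}: a complete Einstein metric on
$\RR^4$ which fills such a cylinder, and contracts different circles at its two ends. Walls of this
general kind were found numerically by Aharony, Minwalla and Wiseman \cite{AMW}. We observe that when
the two circles differ by a very short one, a wall can be made by gluing in a small Taub--NUT space.
We then move the shape of $\TT$ slowly from one wall to the next. Each wall carries one obstruction,
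which is removed by a small change of the conformal infinity. The scalar curvature created by the
motion is negative, but a Hardy inequality absorbs it.

Gluing Ricci-flat bubbles into a collapsed circle fibration is a known device, see \cite{Fo} and,
for nonzero Einstein constant, \cite{Ke}. The blow-up proof of the linear estimates, and the use of
the conformal infinity to remove a cokernel, follow \cite{MP}; the latter idea is Anderson's
\cite{A1}. Closed toric Einstein four-manifolds have recently been constructed by quite different
methods \cite{Oz}, \cite{LS}, \cite{BL}, \cite{ChS}.

In \S 2 we collect the facts we need about the model metrics, and in \S 3 we build the wall. The next
three sections prove a gluing theorem for slowly varying conformal infinities. Theorem~\ref{th:1} and
its corollaries are deduced in \S 7, and \S 8 comments on the remaining space forms.

\section{Preliminaries}

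\subsection{Gauge choice and the Einstein equation}

Write $E(g)=\Ric^g+3g$, and let $E'_g$ be the linearization of $E$. We use the Bianchi gauge
\cite{Bi1}. Thus, with $B^g=\delta^g+\frac12 d\,\tr^g$, we set
\[
N_g(k)=E(g+k)+(\delta^{g+k})^*B^gk,\qquad L_g=2DN_g|_0=2E_g'+2(\delta^g)^*B^g .
\]
Then $L_gk=\nabla^*\nabla k-2\mathring Rk+E(g)\circ k+k\circ E(g)$, where
$(\mathring Rk)_{ij}=R_{ipjq}k^{pq}$. We recall also that $B^gE(g)=0$ and
$2B^g(\delta^g)^*=\nabla^*\nabla-\Ric^g$. On functions, $\Delta=-\nabla^*\nabla$.

\begin{lemma}
If $N_g(k)=0$ and $\omega=B^gk$ tends to zero at infinity, then $E(g+k)=0$.
\label{le:gauge}
\end{lemma}
\begin{pf}
We compute in the metric $g+k$, whose Ricci tensor is $-3(g+k)-\delta^*\omega$. Applying its Bianchi
operator to the equation gives $\nabla^*\nabla\omega=\Ric(\omega)$, and so
\[
\tfrac12\Delta|\omega|^2=|\nabla\omega|^2+3|\omega|^2+\tfrac12\langle\omega,d|\omega|^2\rangle .
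\]
Hence $|\omega|^2$ has no positive maximum.
\end{pf}

\subsection{The model metrics}

\subsubsection{The soliton}

For $r\geq0$ define
\[
a=\cosh^{2/3}(3r/2),\qquad b=a',\qquad x=2^{2/3}e^{-r},\qquad \beta=4\pi/3 .
\]
Then $a^2-b^2=1/a$ and $b'=a+1/(2a^2)$. Let $h=\gamma+\theta^2$ be a metric on a principal circle
bundle over a surface, where $\gamma$ is a metric on the base and $\theta$ is a connection form with
period $\beta$. Since $\beta\, b'(0)=2\pi$,
\begin{equation}
S(\gamma,\theta):=dr^2+a^2\gamma+b^2\theta^2=dr^2+a^2h-a^{-1}\theta^2
\label{eq:S}
\end{equation}
is a smooth metric on the associated plane bundle. From $a=x^{-1}(1+x^3/4)^{2/3}$ we get
\begin{equation}
S(\gamma,\theta)=x^{-2}\left(dx^2+h+x^3(\tfrac13h-\theta^2)+O(x^6)\right).
\label{eq:Sexp}
\end{equation}

Let $K$ be the Gauss curvature of $\gamma$ and write $d\theta=F\,dA_\gamma$. When the base is the
Euclidean plane and $F=0$, we call (\ref{eq:S}) {\it the soliton}. Its curvature operator is diagonal
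in the obvious frame. The base and fibre planes have sectional curvature $-1+a^{-3}$, and the four
mixed planes have sectional curvature $-1-\frac12a^{-3}$. So the soliton is Einstein, and the
eigenvalues of $\mathring R$ on trace-free tensors are
\begin{equation}
1-a^{-3},\qquad 1+\tfrac12a^{-3},\qquad 1+2a^{-3}.
\label{eq:eig}
\end{equation}
For general $(\gamma,\theta)$, the level sets of $r$ have the same principal curvatures as before and
their second fundamental forms are divergence free. Hence $E(S)$ is just the intrinsic Ricci tensor
of these level sets:
\begin{equation}
E(S(\gamma,\theta))=\Big(K-\frac{b^2F^2}{2a^2}\Big)\gamma+\frac{b^4F^2}{2a^4}\,\theta^2
\pm\frac{b^2}{a^2}\,\theta\cdot *_\gamma dF .
\label{eq:ES}
\end{equation}

\subsubsection{The Taub--NUT metric}

Let $(r,\phi,z)$ be cylindrical coordinates for $\xi\in\RR^3$, and put $\rho=|\xi|$. For $\e>0$,
\[
g_{TN}=V|d\xi|^2+V^{-1}\eta^2,\qquad V=1+\frac{\e}{4\pi\rho},\qquad
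\eta=dy-\frac{\e}{4\pi}\,\frac z\rho\,d\phi .
\]
Here $(\phi,y)$ lies in the torus $\TT$ whose lattice has basis
\[
\sigma_\pm=2\pi\del_\phi\pm\tfrac\e2\,\del_y .
\]
This is a complete hyperk\"ahler metric on a manifold $W\cong\RR^4$, and $\e$ only changes its scale.
The circle $\sigma_\pm$ fixes the plane $\Pi_\pm=\{r=0,\ \pm z\geq0\}$, and these two planes meet at
the point $o=\{\rho=0\}$. The forms $d\xi_i$, $\eta$ are a coframe on $W-\{o\}$, and $d\eta=-*dV$.
The closed form $\eta_\pm=dy\mp\frac{\e}{4\pi}d\phi$ is smooth on $W-\Pi_\mp$.

The involution $\iota:(z,y)\mapsto(-z,-y)$ is an isometry and exchanges $\Pi_+$ and $\Pi_-$. For a
symmetric $2$-tensor $k$ on $W$ we set
\[
\Lambda(k)=\tr\,(k|_{T_o\Pi_+})-\tr\,(k|_{T_o\Pi_-}),
\]
the traces being taken with $g_{TN}$. This vanishes when $k$ is $\iota$-invariant.

\subsection{Function spaces}

Our metrics have very short closed curves, so we measure tensors in exponential charts. Suppose that
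$g$ is complete and $|\nabla^j\mathrm{Rm}|\leq C_j\lambda^{-2-j}$, where the scale $\lambda\leq1$ is a
positive Lipschitz function. Let the weight $w>0$ vary by a bounded factor on each ball
$B(p,c\lambda(p))$, $c$ small. Pull back $g$ and $k$ by $\exp_p$ and multiply both by
$\lambda(p)^{-2}$, which does not change $|k|$. Take the $\calC^{j,\al}$ norm of $k$ on the ball of
radius $c$, divide by $w(p)$, and take the supremum over $p$. This defines the norm
$\|k\|_{j,\al,w}$ and the space $\calC^{j,\al}_w$. The Schauder estimate
\begin{equation}
\|k\|_{2,\al,w}\leq C\left(\|L_gk\|_{0,\al,\lambda^{-2}w}+\sup|k|/w\right)
\label{eq:sch}
\end{equation}
holds with no reference to the injectivity radius. We take $\lambda=1$ unless stated otherwise, and we
write $k=\calO(w)$ if $|\nabla^jk|\leq C_j\lambda^{-j}w$ for all $j$.

In the same spirit, we say that a sequence of pointed manifolds converges to a model space if there
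are {\it immersions} of an exhaustion of the model along which the metrics and base points converge.

\subsection{Mapping properties}

All our linear estimates reduce to the following three vanishing statements.

\begin{proposition}
The symmetric $2$-tensor $k$ is zero in each of these cases:
\begin{itemize}
\item[(i)] $(L+t)k=0$ on the upper half-space $\HH^4=\{x>0\}$, $t\geq0$, and $|k|\leq Cx^{5/2}$;
\item[(ii)] $(L+t)k=0$ on the soliton, $t\geq 0$, and $|k|\leq Cx^{5/2}$;
\item[(iii)] $(\nabla^*\nabla-2\mathring R)k=0$ on $(W,g_{TN})$, $k$ is $\TT$-invariant,
$|k|\leq C(1+\rho)^{-1/2}$ and $\Lambda(k)=0$.
\end{itemize}
\label{pr:van}
\end{proposition}
\begin{pf}
When $\Ric=-3g$, the operator $L$ preserves the trace decomposition and acts on the trace by
$-\Delta+6$. If $k$ is trace-free and compactly supported, Koiso's integration by parts \cite{Ko}
gives
\[
\int|\nabla k|^2\geq\int\nabla_ik_{jl}\nabla_jk_{il}
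=\int|\delta k|^2+3|k|^2+\langle\mathring Rk,k\rangle ,
\]
and therefore
\begin{equation}
\int\langle Lk,k\rangle\geq\int3|k|^2-\langle\mathring Rk,k\rangle .
\label{eq:koiso}
\end{equation}

(i) By (\ref{eq:koiso}), $L+t$ has no $L^2$ kernel on $\HH^4$. Its kernel on tensors which are
$O(e^{-\mu d})$, where $d$ is the distance to a point and $0<\mu<3$, equals its $L^2$ kernel
\cite[Theorem C, Proposition D]{L2}. Now suppose that $k(p)\neq0$, and integrate over the stabilizer
of $p$ to form
\[
\tilde k=\int_{SO(4)}\langle (A^*k)(p),k(p)\rangle\,A^*k\ dA .
\]
This solves the same equation, and $\langle\tilde k(p),k(p)\rangle>0$. On the sphere of radius $d$
about $p$, $|\tilde k|$ is bounded by a multiple of the mean of $x^{5/2}$, that is, of
\[
\int_0^\pi(\cosh d-\sinh d\,\cos u)^{-5/2}\sin^2u\,du\leq Ce^{-d/2}.
\]
This is a contradiction.

(ii) Take $k$ trace-free and compactly supported for the moment. By (\ref{eq:eig}) and
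(\ref{eq:koiso}), $\int\langle Lk,k\rangle\geq\int(2-2a^{-3})|k|^2$. Next, $\Delta\log a=3$ and
$|d\log a|^2=1-a^{-3}$, so the positive function $u=a^{-3}$ satisfies $-\Delta u=9a^{-3}u$. With
Kato's inequality this gives $\int|\nabla k|^2\geq\int9a^{-3}|k|^2$, and hence
$\int\langle Lk,k\rangle\geq\int(5a^{-3}-2)|k|^2$. Combining the two bounds with weights $2/3$ and
$1/3$, we see that $L\geq2/3$ on $L^2$.

Now let $k$ be as in the statement. Put $f=\exp(-\frac12\sqrt{1+|q|^2})$, where $q\in\RR^2$ is the
base variable. Then $|df|\leq f/2$. The volume density is comparable to $x^{-3}$ for large $r$, so
$fk$ lies in $H^1$. Thus
\[
0=\int\langle(L+t)k,f^2k\rangle\geq\left(\tfrac23-\tfrac14\right)\int f^2|k|^2 .
\]

(iii) The trace of $k$ is harmonic and decays, so it vanishes. Orient $W$ so that the parallel forms
$\omega_i=\eta\wedge d\xi_i+V*d\xi_i$ are self-dual. As on any hyperk\"ahler four-manifold, we can
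write $k=\sum\omega_i\circ\al_i$, where the anti-self-dual forms $\al_i$ are annihilated by the Hodge
Laplacian. They are invariant under $\del_y$.

The curvature is $O(\rho^{-3})$, so $\Delta|\al_i|\geq-C\rho^{-7/2}$. Comparison with
$C_1\rho^{-1}-C_2\rho^{-3/2}$ gives $|\al_i|=O(\rho^{-1})$, and then $|\nabla\al_i|=O(\rho^{-2})$.
The volume growth is cubic, so we may integrate by parts to get $d\al_i=0$. An invariant
anti-self-dual form can be written as $\eta\wedge\nu-V*\nu$, where $\nu$ is a $1$-form on
$\RR^3-\{0\}$, and its length is a constant multiple of the Euclidean length of $\nu$. It is closed
exactly when $\nu=df$ with $Vf$ harmonic. Here $df$ is bounded and decays, so $Vf=c_1V+c_2$.
Consequently each $\al_i$ is a multiple of the form $\al_0$ given by $f=1/V$. Note that
$\al_0(o)\neq0$.

Rotation about the $z$ axis fixes $\al_0$ and $\omega_3$ and rotates $\omega_1,\omega_2$. Hence
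$k=c\,\omega_3\circ\al_0$. At $o$, the forms $\omega_3$ and $\al_0$ are nonzero and $\TT$-invariant,
so $\omega_3\circ\al_0$ is a nonzero multiple of $g_{TN}|_{T_o\Pi_+}-g_{TN}|_{T_o\Pi_-}$. The
condition $\Lambda(k)=0$ now gives $c=0$.
\end{pf}

\begin{lemma}
Let $g$ be complete, with all derivatives of its curvature bounded, and let $w$ be comparable to a
smooth function whose logarithm has bounded first and second derivatives. Suppose that every
divergent sequence $p_i$ has a subsequence along which $g$ converges to $\HH^4$ or to the soliton,
with $w/w(p_i)$ bounded in the limit by $Cx^{5/2}$. Then $L_g:\calC^{2,\al}_w\to\calC^{0,\al}_w$ is
Fredholm of index zero. The same is true on the tensors invariant under a compact group of isometries
which preserves $w$.
\label{le:index}
\end{lemma}
\begin{pf}
For each $t\geq0$ there is a compact set $Q$ such that
$\|k\|_{2,\al,w}\leq C(\|(L_g+t)k\|_{0,\al,w}+\sup_Q|k|)$. Otherwise (\ref{eq:sch}) would produce, in
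the limit along a divergent sequence, a nonzero solution excluded by Proposition~\ref{pr:van}. So
$L_g+t$ is semi-Fredholm, and its index does not depend on $t$. For large $t$ it is invertible, by the
maximum principle for $|k|/w$ and an exhaustion.
\end{pf}

\section{The domain wall}

We fix a smooth function $\chi:\RR\to[0,1]$ which vanishes on $(-\infty,-1]$ and satisfies
$\chi(t)+\chi(-t)=1$. Put $\psi(r)=\chi(4r-3)$ and $\jz=(1+z^2)^{1/2}$. From now on all tensors are
$\TT$-invariant.

\subsection{Joining two solitons}

Let $c_\e^2=1-\e^2/4\beta^2$ and consider the flat metrics
\[
G=\tfrac49c_\e^2\,d\phi^2+dy^2,\qquad h=dz^2+G
\]
on $\TT$ and $\TT\times\RR$. The form $G$ is characterized by
\begin{equation}
|\sigma_+|=|\sigma_-|=\beta,\qquad|\sigma_+-\sigma_-|=\e .
\label{eq:G}
\end{equation}
The unit covectors dual to $\sigma_\pm$ are
\[
\theta_\pm=\tfrac23c_\e^2\,d\phi\pm\tfrac{3\e}{8\pi}\,dy=\tfrac23\,d\phi\pm\tfrac{3\e}{8\pi}\,\eta_\pm .
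\]
Thus $h$ has the two Einstein fillings
\[
g_\pm=dr^2+a^2h-a^{-1}\theta_\pm^2=dr^2+a^2(dz^2+c_\e^2\eta_\pm^2)+b^2\theta_\pm^2 ,
\]
and we regard $g_\pm$ as a smooth metric on $W-\Pi_\mp$.

In this subsection and the next we use the scale $\lambda=\min(1,\e+\rho)$, and constants are
independent of $\e$. The first expression for $g_\pm$ shows that
\begin{equation}
g_+-g_-=-\frac{c_\e^2\,\e}{\pi a}\,d\phi\cdot dy=\calO(\e x^3/\lambda)\qquad\mbox{where}\quad
|z|\leq r,\ \ \rho\geq\e .
\label{eq:c1}
\end{equation}
Where $\pm z\geq-r$ and $\e\leq\rho\leq1$, we compare the second expression, and also $g_{TN}$, with
the flat metric $|d\xi|^2+\eta_\pm^2$. This gives
\begin{equation}
g_\pm-g_{TN}=\calO(\rho^2+\e/\rho).
\label{eq:c2}
\end{equation}
Now set $\chi_0=\chi(z/\tanh r)$, $\chi_\e=\chi(2\e^{-1/3}\rho-3)$ and
\[
g_\e=(1-\chi_\e)\,g_{TN}+\chi_\e\left(\chi_0\,g_++(1-\chi_0)\,g_-\right).
\]
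This is a complete $\iota$-invariant metric on $W$, with curvature $\calO(\lambda^{-2})$, and it
equals $g_\pm$ for $\pm z\geq1$. We use the weights
\[
w_\nu=\lambda^{-1/2}x^{5/2}\jz^{-\nu},\qquad\nu\in\{0,2\}.
\]
By (\ref{eq:c2}), $E(g_\e)=\calO(1)$ for $\rho\leq2\e^{1/3}$. Elsewhere $E(g_\e)$ is supported in
$|z|\leq\tanh r$, and by (\ref{eq:c1}) it is $\calO(\e x^3\lambda^{-3})$. Hence
\begin{equation}
\|E(g_\e)\|_{0,\al,\lambda^{-2}w_2}\leq C\e^{5/6}.
\label{eq:err1}
\end{equation}

\subsection{Perturbation to an Einstein metric}

\begin{proposition}
Let $\nu\in\{0,2\}$ and let $\e$ be small. If $k\in\calC^{2,\al}_{w_\nu}$ and $\Lambda(k)=0$, then
\[
\|k\|_{2,\al,w_\nu}\leq C\,\|L_{g_\e}k\|_{0,\al,\lambda^{-2}w_\nu}.
\]
\label{pr:lin1}
\end{proposition}
\begin{pf}
If not, then by (\ref{eq:sch}) there are $\e_i\to0$, tensors $k_i$ and points $p_i$ with
\[
\Lambda(k_i)=0,\quad|k_i|\leq w_\nu,\quad|k_i(p_i)|\geq\tfrac12w_\nu(p_i),\quad
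\|L_{g_{\e_i}}k_i\|_{0,\al,\lambda^{-2}w_\nu}\to0 .
\]
Divide $k_i$ by $w_\nu(p_i)$ and rescale by $\lambda(p_i)^{-2}$. After passing to a subsequence, we
obtain a nonzero limit $k$ in one of the following four situations.

If $\rho(p_i)/\e_i$ is bounded, the limit space is Taub--NUT, and $k$ contradicts
Proposition~\ref{pr:van}(iii).

If $\rho(p_i)/\e_i\to\infty$ and $\rho(p_i)\to0$, consider the components of $k_i$ in the coframe
$d\xi_1,d\xi_2,d\xi_3,\eta$. These are functions of $\xi$. By (\ref{eq:c2}), and since
$d\eta=\calO(\e\rho^{-2})$, the rescaled coframe becomes orthonormal and parallel in the limit. So the
components of $k$ are harmonic on $\RR^3-\{0\}$ and bounded by $C|\xi|^{-1/2}$. They therefore
vanish.

Suppose next that $\rho(p_i)$ is bounded below and $r(p_i)$ is bounded. In the same coframe,
$d\eta\to0$ and $g_{\e_i}\to dr^2+\frac49b^2d\phi^2+a^2(dz^2+\eta^2)$ away from $\xi=0$. If
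$|z(p_i)|\to\infty$, we translate in $z$ and get a solution on the soliton with $|k|\leq Cx^{5/2}$. If
$z(p_i)$ is bounded, we get a solution, independent of $y$, on the complement of the line $\xi=0$ in
the soliton. This line has codimension three and $|k|\leq C\rho^{-1/2}$ near it, so the singularity
is removable. Both cases contradict Proposition~\ref{pr:van}(ii).

Finally, if $r(p_i)\to\infty$, the limit space is $\HH^4$ and $k$ contradicts
Proposition~\ref{pr:van}(i).
\end{pf}

\begin{proposition}
For small $\e$ there is an Einstein metric $g_W=g_\e+k_W$ on $W$ with $k_W=\calO(w_2)$. Moreover, if
$k\in\calC^{2,\al}_{w_0}$, $L_{g_W}k=0$ and $\Lambda(k)=0$, then $k=0$.
\label{pr:wall}
\end{proposition}
\begin{pf}
We work with $\iota$-invariant tensors, for which $\Lambda=0$, and with $\nu=2$. By
Proposition~\ref{pr:lin1} and Lemma~\ref{le:index}, $L_{g_\e}$ is then invertible, and its inverse is
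bounded uniformly in $\e$. Since $w_2\leq C\e^{-1/2}$, the remainder
$Q(k)=N_{g_\e}(k)-E(g_\e)-\frac12L_{g_\e}k$ satisfies
\[
\|Q(k_1)-Q(k_2)\|_{0,\al,\lambda^{-2}w_2}\leq C\e^{-1/2}\left(\|k_1\|+\|k_2\|\right)\|k_1-k_2\|
\]
as long as $\e^{-1/2}\|k_j\|$ is small, where $\|\cdot\|=\|\cdot\|_{2,\al,w_2}$. In view of
(\ref{eq:err1}), the map $k\mapsto-2L_{g_\e}^{-1}(E(g_\e)+Q(k))$ is a contraction of a ball of radius
$C\e^{5/6}$. Let $k_W$ be its fixed point. Elliptic regularity bounds the higher derivatives of
$k_W$, and $g_W$ is Einstein by Lemma~\ref{le:gauge}.

The norm of $L_{g_W}-L_{g_\e}:\calC^{2,\al}_{w_0}\to\calC^{0,\al}_{\lambda^{-2}w_0}$ is
$O(\e^{1/3})$. So the last assertion follows from Proposition~\ref{pr:lin1} with $\nu=0$.
\end{pf}

{\it We now fix $\e$ for the rest of the paper}, and return to the scale $\lambda=1$. Constants may
depend on $\e$. In particular $k_W=\calO(x^{5/2}\jz^{-2})$.

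\subsection{The obstruction}

The wall can be translated in $z$, so without the symmetry $\iota$ we must expect a cokernel. We
shall fill it with a deformation $e$ which lengthens $\sigma_+$ but not $\sigma_-$ at infinity.

Let $\vartheta_\pm$ be the angular coordinates on $\TT$ for which
$\sigma_\pm=\del/\del\vartheta_\pm$. Let $D$ be the Lie derivative along the multivalued field
$\vartheta_+\sigma_+$. On invariant tensors $D$ is well defined and algebraic,
$Dk=2\,d\vartheta_+\cdot k(\sigma_+,\cdot)$, and for $r\geq1/2$ it is bounded with all its
derivatives. Write $\dot G=DG$. We also use the multivalued field
\[
Z=\psi(r)\del_r-z\del_z-\vartheta_-\sigma_- .
\]
The tensor $Dg_-$ is smooth for $z<0$, and $\calL_Zg_+$ is smooth for $z>0$. Both are independent of
$z$ and, being locally Lie derivatives, solve the linearized Einstein equation. If we write
$g_+=dr^2+g_r$, then (\ref{eq:Sexp}) shows that for $r\geq1$,
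\begin{equation}
\calL_Zg_+=Dg_++H,\qquad H=\del_rg_r-2g_r=x\,(3\theta_+^2-h)+\calO(x^6).
\label{eq:H}
\end{equation}
With $\chi_\pm=\chi(\pm z-3)$, define
\[
e=\psi\,Dg_W+\chi_-\,(1-\psi)\,Dg_-+\chi_+\left(\calL_Zg_+-\psi\,Dg_+\right).
\]
For $z\leq-4$ this differs from $Dg_-$ by $\psi Dk_W$, and for $z\geq4$ it differs from $\calL_Zg_+$
by the same term. For $r\geq1$ it equals $Dg_W+\chi_+H$. Hence
\begin{equation}
e=\psi\,x^{-2}\dot G+\calO(x^{5/2}),\qquad E'_{g_W}(e)=\calO(x^{5/2}\jz^{-2}).
\label{eq:e}
\end{equation}

\begin{proposition}
Suppose that $s\in\RR$ and $k=\calO(x^{5/2})$ satisfy $\frac12L_{g_W}k+sE'_{g_W}(e)=0$ and
$\Lambda(k)=0$. Then $s=0$ and $k=0$.
\label{pr:obs}
\end{proposition}
\begin{pf}
Unmarked operators refer to $g_W$. Since $BE'=0$, the form $\omega=Bk$ solves
$(\nabla^*\nabla+3)\omega=0$. It is bounded, so it vanishes by the Omori--Yau maximum principle.
Thus $\calG(k+se)=0$, where
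\[
\calG u=E'(u)-\tfrac12\,(\tr\, E'(u))\,g_W .
\]
Up to a constant factor, $\calG$ is the Hessian of the Hilbert action. It is formally self-adjoint,
it annihilates Lie derivatives of $g_W$, and its image is divergence free \cite{Be}.

Let $U$ be a smooth vector field equal to $\del_z$ outside a compact set, and put
$\kappa=\calL_Ug_W$. We have $\del_z=\calO(x^{-1})$, so $\kappa=\calO(x^{3/2}\jz^{-2})$. For large $r$
the volume form is comparable to $x^{-3}\,dr\,dz\,dA_G$. Since $5/2+3/2>3$, we may integrate by parts
to get $\int\langle\calG k,\kappa\rangle=\int\langle k,\calG\kappa\rangle=0$. On the other hand, by
(\ref{eq:e}) and the divergence theorem,
\begin{equation}
\int_W\langle\calG e,\kappa\rangle=2\lim_{R\to\infty}\int_{r=R}(\calG e)(\del_z,{\bf n}),
\label{eq:flux}
\end{equation}
where ${\bf n}$ is the outer unit normal. Terms in $\calG e$ which are $\calO(x^{11/2}\jz^{-2})$ do
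not contribute to this limit.

For $r\geq1$ we have $E'(Dg_W)=0$, so $E'(e)=E'(\chi_+H)$. Up to a negligible term this equals
$E'_{g_+}(\chi_+H)$, which is $\calO(x^3)$ and supported in $2\leq z\leq4$. We may therefore compute
the limit with the hyperbolic metric $x^{-2}(dx^2+h)$, with ${\bf n}=-x\del_x$, and with the leading
term of $H$ in (\ref{eq:H}). For any metric $x^{-2}(dx^2+h_x)$, the Codazzi equation reads
\[
\Ric(\del_x,\del_z)=\tfrac12\left(\mathrm{div}_{h_x}\del_xh_x-d\,\tr_{h_x}\del_xh_x\right)(\del_z).
\]
The variation of $h_x$ is the trace-free tensor $\chi_+x^3(3\theta_+^2-h)$, so the variation of the
right side is $-\frac32x^2\chi_+'$. It follows that (\ref{eq:flux}) equals
$3\,\mathrm{Area}(\TT,G)\neq0$. Thus $s=0$, and then $k=0$ by Proposition~\ref{pr:wall}.
\end{pf}

\section{The approximate solution}

We now write $\TT=\RR^2/\ZZ^2$. A {\it chain} is a sequence $v_0,\ldots,v_{m+1}\in\ZZ^2$, $m\geq1$,
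in which consecutive vectors form a basis. Choose numbers $z_0<\cdots<z_m$. Starting from
$[z_0,z_m]\times[0,\infty]_r\times\TT$, collapse the circle $v_0$ over $z=z_0$, the circle $v_{m+1}$
over $z=z_m$, and the circle $v_j$ over $\{r=0,\ z_{j-1}\leq z\leq z_j\}$ for $1\leq j\leq m$. The
result is a compact manifold $M$ with boundary $Y=\{r=\infty\}$. If
\begin{equation}
v_{j+1}=-v_{j-1}-n_jv_j,
\label{eq:rec}
\end{equation}
then $M$, suitably oriented, is the linear plumbing with Euler numbers $n_j$, see \cite{OR}. The
circle $v_j$ acts freely on $Y_j=Y\cap\{z_{j-1}\leq z\leq z_j\}$.

For $1\leq j\leq m-1$ we identify $(\sigma_-,\sigma_+)$ with $(v_j,v_{j+1})$, and denote by $G_j$ and
$\dot G_j$ the forms which then correspond to $G$ and $\dot G$.

\begin{definition}
Let $h$ be an invariant metric on $Y$, with $z$ the arclength on $Y/\TT$. We say that $h$ is
$\tau$-slow if the following hold.
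\begin{itemize}
\item[(a)] On $Y_j$ the circles $v_j$ have length $\beta$, so that $h=\gamma_j+\theta_j^2$ there.
\item[(b)] The curvatures $K$ and $F$ of $(\gamma_j,\theta_j)$, and their covariant derivatives of
order at most $1/\tau$, are bounded by $\tau$.
\item[(c)] For $1\leq j\leq m-1$ there are $\ell_j\geq1/\tau$ such that the intervals
$|z-z_j|\leq3\ell_j$ are disjoint, lie in $(z_0,z_m)$, and $h=dz^2+G_j$ over them.
\end{itemize}
\end{definition}

Given such a metric and $s\in\RR^{m-1}$, put
\[
\varphi_j=\chi\left(3-2|z-z_j|/\ell_j\right),\qquad h_s=h+\sum_js_j\,\varphi_j\,\dot G_j .
\]
The cutoff $\varphi_j$ equals $1$ for $|z-z_j|\leq\ell_j$ and vanishes for $|z-z_j|\geq2\ell_j$.

\begin{theorem}
There are $\tau_0>0$ and $C$, depending only on $m$, with the following property. If $h$ is
$\tau$-slow and $\tau<\tau_0$, then $M$ carries an invariant PE metric with conformal infinity
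$[h_s]$ for some $s$ with $|s|\leq C\tau^{1/2}$.
\label{th:2}
\end{theorem}

To begin the proof, identify $W_j=M\cap\{|z-z_j|<3\ell_j\}$ with $W\cap\{|z|<3\ell_j\}$. Let $e_j$ and
$\Lambda_j$ be the resulting copies of $e$ and $\Lambda$. Define a smooth metric $\hat g$ on the
interior of $M$ to be $g_\e+\varphi_jk_W$ on $W_j$, and $S(\gamma_j,\theta_j)$ over the rest of $Y_j$.
These agree near the ends of $W_j$, where both equal $g_\pm$. Our approximate solutions are
\[
g_s=\hat g+\sum_js_j\,\varphi_j\,e_j-\psi(r)\,P(h_s),
\]
where $P(h)=\Ric^h-\frac14\Scal^h\,h$ is the Schouten tensor. From here on the weight is always
$w=x^{5/2}$, and constants do not depend on $h$ or $\tau$.

\begin{proposition}
For $\tau$ small, the map $s\mapsto E(g_s)\in\calC^{0,\al}_w$ and its first two derivatives are
uniformly bounded on a fixed neighbourhood of $0$. Furthermore
$\|E(g_0)\|_{0,\al,w}\leq C\tau^{1/2}$.
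\label{pr:err2}
\end{proposition}
\begin{pf}
The first claim is clear for $r\leq1$. For $r\geq1$, (\ref{eq:Sexp}) and (\ref{eq:e}) give
\begin{equation}
g_s=x^{-2}\left(dx^2+h_s-x^2P(h_s)\right)+u_s,
\label{eq:gs}
\end{equation}
where $u_s$ is affine in $s$, with coefficients which are uniformly $\calO(x^{5/2})$. The first term
is the Fefferman--Graham expansion of $h_s$ to second order \cite{FG}. Its error $E$ is therefore
$\calO(x^3)$, and so are the derivatives of this error in $s$. This proves the first claim.

On $W_j$ we have $P(h)=0$, and $E(g_0)$ comes only from cutting off $k_W$. So it is
$\calO(\ell_j^{-2}x^{5/2})$ there. On the rest of $M$, $E(g_0)=\calO(\tau x^2)$ by (\ref{eq:ES}) and
(b). It is also $\calO(x^3)$, because $u_0=\calO(x^3)$ there. We take the geometric mean of these two
bounds.
\end{pf}

\section{Linear estimates}

Let $f_j=\del_{s_j}E(g_s)|_{s=0}$. This tensor is uniformly bounded in $\calC^{0,\al}_w$ and is
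supported in $W_j$. For $|z-z_j|<\ell_j$ the metric $h_s$ is flat and $g_0=g_W$, so
$f_j=E'_{g_W}(e)$ there. The linearization at the origin of
\[
{\mathcal N}(s,k)=\left(N_{g_s}(k),\,\Lambda_1(k),\ldots,\Lambda_{m-1}(k)\right)
\]
is
\[
{\mathcal A}(s,k)=\Big(\tfrac12L_{g_0}k+\sum_js_jf_j,\,\Lambda_1(k),\ldots,\Lambda_{m-1}(k)\Big).
\]

\begin{proposition}
For $\tau$ small,
\[
{\mathcal A}:\RR^{m-1}\oplus\calC^{2,\al}_w\longrightarrow\calC^{0,\al}_w\oplus\RR^{m-1}
\]
is an isomorphism, and its inverse is bounded uniformly over all $\tau$-slow metrics.
\label{pr:lin2}
\end{proposition}
\begin{pf}
By Lemma~\ref{le:index}, ${\mathcal A}$ has index zero, so it suffices to bound it from below. If this
fails, there are $\tau_i$-slow metrics with $\tau_i\to0$, and pairs $(s^{(i)},k_i)$ of norm one, such
that ${\mathcal A}(s^{(i)},k_i)\to0$.

Fix $j$. The regions $|z-z_j|<\ell_j$ exhaust $W$, so a subsequence of $(s^{(i)}_j,k_i)$ converges
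locally to a pair satisfying the hypotheses of Proposition~\ref{pr:obs}. This pair is zero. We
conclude that $s^{(i)}\to0$, and that $k_i\to0$ on compact subsets of each copy of $W$.

It follows that $\|L_{g_0}k_i\|_{0,\al,w}\to0$ while $\|k_i\|_{2,\al,w}\to1$. By (\ref{eq:sch}) there
are points $p_i$ with $|k_i(p_i)|\geq c\,w(p_i)$, $c>0$, and these points leave every compact subset
of each copy of $W$. If $r(p_i)\to\infty$, the metrics converge to $\HH^4$ by (\ref{eq:gs}).
Otherwise we may assume that $r(p_i)$ is bounded, that $p_i$ lies over one fixed $Y_j$, and that the
distance from $z(p_i)$ to $z_1,\ldots,z_{m-1}$ tends to infinity. Pull back $(\gamma_j,\theta_j)$ by
the exponential map of $\gamma_j$, and use the radial gauge for $\theta_j$. By (b) and the decay of
$k_W$, the metrics converge to the soliton. In both cases $k_i/w(p_i)$ subconverges to a nonzero
solution of $Lk=0$ with $|k|\leq Cx^{5/2}$, contrary to Proposition~\ref{pr:van}.
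\end{pf}

\section{Proof of Theorem 2}

The metric $g_s$ depends smoothly on $s$ in the unweighted H\"older norms, with uniform bounds. The
difference $N_{g_s}(k)-E(g_s)$ is a smooth expression in the $2$-jets of $g_s$ and $k$ which vanishes
when $k=0$. Together with Proposition~\ref{pr:err2}, this shows that ${\mathcal N}$ has uniformly
bounded second derivatives on a fixed ball, and that $\|{\mathcal N}(0,0)\|\leq C\tau^{1/2}$. By
Proposition~\ref{pr:lin2}, $\mathrm{Id}-{\mathcal A}^{-1}{\mathcal N}$ is a contraction of a smaller
fixed ball once $\tau$ is small. So ${\mathcal N}$ has a unique zero in that ball, and it satisfies
\[
|s|+\|k\|_{2,\al,w}\leq C\tau^{1/2}.
\]
Elliptic regularity gives $k=\calO(x^{5/2})$, and $g=g_s+k$ is Einstein by Lemma~\ref{le:gauge}. By
(\ref{eq:gs}), $x^2g$ extends to a $\calC^{2,1/2}$ metric on $M$ which induces $h_s$ on $Y$. This
proves the theorem. Since $h_s$ is smooth, $g$ even has a smooth compactification, after a
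diffeomorphism fixing the boundary \cite{CDLS}.

\section{Scalar positive conformal infinities}

\subsection{Proof of Theorem 1}

Given the $n_j$, define a chain by (\ref{eq:rec}). By Theorem~\ref{th:2} it is enough to prove the
following statement. The point is that $s_*$ does not depend on $\tau$.

\begin{proposition}
There is $s_*>0$ such that, for every chain and every $\tau>0$, there is a $\tau$-slow metric $h$ for
which $[h_s]$ is positive whenever $|s|\leq s_*$.
\label{pr:pos}
\end{proposition}
\begin{pf}
Let ${\mathcal H}$ be the space of flat metrics of unit area on $\TT$, with the norm
$|\Phi'|^2=\frac12\tr\,(\Phi^{-1}\Phi')^2$ on its tangent vectors. For any path $\Phi$ in
${\mathcal H}$, the metric $dt^2+\Phi(t)$ has scalar curvature $-\frac12|\Phi'|^2$.

We first make the two ends of $Y$. Take a rotationally symmetric disc with $K\geq0$ which is
cylindrical near its boundary, and dilate it until (b) holds. Its product with a circle of length
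$\beta$ is a solid torus. We use one copy in which $v_0$ rotates the disc and $v_1$ the circle, and
another in which $v_{m+1}$ rotates the disc and $v_m$ the circle. Rescale both by a constant so that
their boundaries have unit area, and call the boundary metrics $\Phi_0,\Phi_m\in{\mathcal H}$. On
these caps the scalar curvature is nonnegative and not identically zero. Hence there is $t_0>0$ such
that every invariant function $u$, with boundary value $u_\del$, satisfies
\begin{equation}
\int_{\rm cap}8|du|^2+\Scal\,u^2\geq8\,u_\del^2/t_0 .
\label{eq:cap}
\end{equation}

For $1\leq j\leq m-1$ let $\Phi_j\in{\mathcal H}$ be proportional to $G_j$. Choose a smooth path
$\Phi:\RR\to{\mathcal H}$ of speed at most $1$ which equals $\Phi_0$ near $-\infty$, equals $\Phi_m$
near $+\infty$, and equals $\Phi_j$ on disjoint intervals $[\zeta_j-1,\zeta_j+1]$, where
$\zeta_1<\cdots<\zeta_{m-1}$. For large $T$ put
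\[
\zeta(t)=\log\frac{t}{T-t},\qquad\tilde h=dt^2+\Phi(\zeta(t)),\qquad t_0\leq t\leq T-t_0 .
\]
This is a product near both ends, and attaching the caps gives a smooth metric $\tilde h$ on $Y$. On
the neck its scalar curvature is at least $-\frac12\zeta'^2$.

Divide $Y$ into the pieces $Y_j$ along the tori $\zeta=\zeta_j$. Set $h=\Omega^2\tilde h$, where
$\Omega=\beta/|v_j|_{\tilde h}$ on $Y_j$. By (\ref{eq:G}), $\Omega$ is smooth. Where
$|\zeta-\zeta_j|\leq1$ it equals a constant depending only on $\e$, and $h=dz^2+G_j$. Condition (a)
holds by construction, and (b) holds on the caps. On the neck, $\Phi(\zeta(t))$ and $\Omega$ are fixed
smooth functions of $t/T\in[0,1]$, so (b) holds there for large $T$. Let $3\ell_j$ be the distance
from $z_j$ to the nearer end of the interval $|\zeta-\zeta_j|\leq1$. Since
$\zeta'=4T^{-1}\cosh^2(\zeta/2)$, the number $\ell_j$ is comparable to $1/\zeta'$ on this interval,
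with constants depending only on $\e$. In particular (c) holds for large $T$.

The metric $\tilde h_s=\Omega^{-2}h_s$ differs from $\tilde h$ only on these intervals, where
$\tilde h$ is flat. There its tori have area $1+O(|s|)$ and its scalar curvature is
$O(|s|\ell_j^{-2})=O(|s|\zeta'^2)$, again with constants depending only on $\e$. So there is $s_*$,
depending only on $\e$, such that for $|s|\leq s_*$ and invariant $u$,
\[
\int_{\rm neck}\left(8|du|^2+\Scal\,u^2\right)dV_{\tilde h_s}\geq
\int_{t_0}^{T-t_0}\left(7u'^2-\zeta'^2u^2\right)dt .
\]
Extend $u$ linearly from $[t_0,T-t_0]$ to $[0,T]$, so that $u(0)=u(T)=0$. By (\ref{eq:cap}), each cap
contributes at least $8\int u'^2$, taken over the corresponding added interval. The positive function
$\sqrt{t(T-t)}$ solves $-f''=\frac14\zeta'^2f$, which gives the Hardy inequality
$\int_0^T\zeta'^2u^2\leq4\int_0^Tu'^2$. Altogether
\[
\int_Y\left(8|du|^2+\Scal\,u^2\right)dV_{\tilde h_s}\geq3\int_0^Tu'^2\,dt .
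\]
The first eigenfunction of the conformal Laplacian of $\tilde h_s$ is invariant and nowhere zero. The
last inequality shows that its eigenvalue is positive, so $[h_s]$ is positive.
\end{pf}

\subsection{Proof of Corollary 1}

Every lens space bounds a linear plumbing, given by a continued fraction expansion, and
$S^2\times S^1$ bounds $S^2\times D^2$. So these are covered by Theorem~\ref{th:1}.

A prism manifold is obtained by attaching a solid torus, with some meridian $v_0$, to the quotient of
$\TT\times[-1,1]$ by the involution
\[
I(\vartheta_1,\vartheta_2,\zeta)=(\vartheta_1+\tfrac12,-\vartheta_2,-\zeta).
\]
Let $J=\mathrm{diag}(-1,1)$. Using the Euclidean algorithm, choose $v_0,\ldots,v_n$, $n\geq1$, so that
consecutive vectors form a basis and $v_n=(0,1)$. Setting $v_{n+i}=Jv_{n-i}$ gives a chain with
$m=2n-1$, and the corresponding $Y$ is a double cover of the prism manifold.

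In the proof of Proposition~\ref{pr:pos}, take $\Phi$ constant and diagonal near $\zeta=0$, with
$\Phi(-\zeta)=J^*\Phi(\zeta)$. Then $I$ is an isometry of $h$, and it extends to $M$, preserving $r$.
A fixed point would lie over $\zeta=0$. The only circle collapsed there is $v_n$, so $\vartheta_1$ is
well defined there, and $I$ shifts it by $\frac12$. Thus $I$ acts freely on $M$.

Insert the walls and the tensors $e_j$ in the half $\zeta<0$ as in \S 4, and use their images under $I$
in the other half. These images are isometric copies of $(W,g_W,e)$, so the estimates are unchanged.
The zero of ${\mathcal N}$ found in \S 6 is unique, hence $I$-invariant. The quotient $M/I$ is then a
PE filling of the prism manifold. Its conformal infinity is positive, because the first eigenfunction
on $Y$ descends to it.

Finally, the boundary connected sum of two positive fillings is a positive filling
\cite[Theorem 1 and \S 6]{MP}. For degenerate summands that theorem uses unique continuation from the
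conformal infinity, which is proved in \cite{Bi2}.

\subsection{Proof of Corollary 2}

The case $X=S^4$ is hyperbolic space. Each of the other manifolds listed has an effective action of
$\TT$, and the complement of an invariant ball about a fixed point is a linear plumbing \cite{OR}. So
Theorem~\ref{th:1} applies to it.

The other direction combines known results, along the lines of \cite{GH}. The manifold $X$ is simply
connected by \cite{CG}. By \cite{L1} and \cite{Q}, the filling has a conformal compactification of
positive scalar curvature, whose boundary is totally geodesic and itself has positive scalar
curvature. The space of such metrics on $S^3$ is connected \cite{Ma}, so the boundary metric extends
over a ball with positive scalar curvature and a product collar \cite{GrL}. Gluing and smoothing gives
a metric of positive scalar curvature on $X$. If $X$ is spin, its signature therefore vanishes by the
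Lichnerowicz theorem. The list now follows from the theorems of Donaldson and Freedman.

\section{Polyhedral space forms?}

The space forms not covered by Corollary~\ref{co:1} are Seifert fibred over the orbifolds
$S^2(2,3,p)$, $p=3,4,5$. When the base is large, (\ref{eq:S}) is an approximate Einstein metric on a
disc bundle with three cyclic singularities, and one would like to resolve each of them by a chain of
walls.

We indicate, only heuristically, why our method does not do this. The walls need a long, nearly flat
neck around each exceptional fibre. The complement of such a fibre is Seifert fibred over a hyperbolic
orbifold. Its double is aspherical and not flat, so it has no metric of nonnegative scalar curvature.
A long flat neck should therefore be incompatible with positivity. What seems to be needed instead is
a smooth filling of the flat manifold $(\RR^2\times S^1)/\ZZ_p$, $p\leq5$, asymptotic to the quotient
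of the soliton. That problem has no small parameter, and we leave it open.

\end{document}
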